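\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sH}{\mathsf{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\title[Second Order BSDEs without Convexity]{Second Order BSDEs without Convexity:\\ Borel Terminal Values and Zero-Sum Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve, in the sense of Perron, second order BSDEs whose nonlinearity is uniformly elliptic, has quadratic growth, and is neither convex nor concave in the second order variable. The bounded terminal value may depend on the terminal position in an arbitrary Borel way. It follows that, under the Isaacs condition, non-degenerate zero-sum games in which both players control the volatility have a value for every bounded Borel terminal payoff. The proof uses Martin's Borel determinacy theorem, and our existence statement in turn implies Borel determinacy.
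\end{abstract}
\maketitle

\section{Introduction}
On a Wiener space, a backward stochastic differential equation (BSDE) asks for adapted processes $(Y,Z)$ such that
$$Y_t=\xi+\int_t^1 g_s(Y_s,Z_s)ds-\int_t^1Z_sdB_s,\quad 0\le t\le 1.$$
It was solved by Pardoux and Peng \cite{PP} for Lipschitz generators, and by Kobylanski \cite{KO} for generators of quadratic growth and bounded $\xi$. This theory needs no convexity of $g$ and no regularity of $\xi$. It therefore gives a value to zero-sum games with measurable payoffs, as long as the players control only the drift (Hamad\`ene and Lepeltier \cite{HL}).

Cheridito et al.\ \cite{CSTV} introduced second order BSDEs (2BSDEs) in order to reach fully nonlinear equations, and hence control of the volatility. With $\hat a$ the density of $\langle B\rangle$ and $K$ a slack process, such an equation reads
\begin{equation}\label{key}
Y_t=\xi+\int_t^1\Big(H_s(Y_s,Z_s,\Gamma_s)-\tfrac12\tr(\hat a_s\Gamma_s)\Big)ds-\int_t^1Z_sdB_s+K_1-K_t .
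\end{equation}
They proved uniqueness in a Markovian setting, with existence when the associated PDE has a smooth solution. Soner et al.\ \cite{STZ} obtained wellposedness by imposing (\ref{key}) under a non-dominated class of measures and optimizing out $\Gamma$. This replaces $H$ by its conjugate, so the solution depends only on the convex envelope of $H$ in $\Gamma$. Possama\"i and Zhou \cite{PZ} and Lin \cite{Lin} extended the theory to quadratic growth, with applications to robust utility maximization (see also \cite{MPZ}). In these works $\xi$ is a limit of uniformly continuous functions.

Each of the two restrictions, convexity and continuity, has since been lifted while the other was kept. In the convex case, measurable selection removes all regularity: see Nutz and van Handel \cite{NvH}, Possama\"i et al.\ \cite{PTZ} and, for jumps, \cite{PRS}. Without convexity, the problem is a zero-sum game in which both players act on the volatility. Its value is known to exist for continuous payoffs, by Fleming and Souganidis \cite{FS}, Buckdahn and Li \cite{BL} and S\^irbu \cite{Si} in the Markovian case, and, under further assumptions, by Pham and Zhang \cite{PhZ} and Possama\"i et al.\ \cite{PToZ} in the path-dependent case.

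To our knowledge, it has not been known whether both restrictions can be dropped together, even for $\xi=g(B_1)$ with $g$ Borel. The usual tools do not apply. The law of $B_1$ can be singular for a uniformly elliptic volatility (Fabes and Kenig \cite{FK}), so there is no reference measure for $g$. A supremum of infima does not commute with monotone limits, so there is no monotone class argument.

Our aim is to settle this question for uniformly elliptic $H$. We allow quadratic growth in $z$, path dependence of the kind treated in \cite{Lin}, and volatilities that depend on the state. The terminal value is bounded, Borel, and uniformly continuous only among paths with the same endpoint. This class contains every bounded uniformly continuous functional and every bounded Borel function of $B_1$. We prove that the infimum of the supersolutions of (\ref{key}) equals the supremum of its subsolutions (Theorem \ref{main}), and that this common solution is the value of the associated game (Theorem \ref{game}). Two results mark the limits of the theory. The statement is false for general Borel functionals of the path (Remark \ref{false}). Its pathwise form implies Borel determinacy, and cannot be extended in ZFC to indicators of analytic sets (Proposition \ref{converse}).

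The auxiliary game in our proof is adapted from Martin's treatment of Blackwell games \cite{M2}; see also Maitra and Sudderth \cite{MS}. Here its moves are Lipschitz terminal data for fully nonlinear PDEs. Parabolic smoothing turns a winning strategy into a process that tracks the actual path and ends with exactly the right endpoint. The smoothing estimate follows Ishii and Lions \cite{IL} and Andrews and Clutterbuck \cite{AC}. Our supersolutions are modelled on the second order target problems of Soner and Touzi \cite{ST}, and their construction on Perron's method as used in \cite{CIL,Si}.

Section 2 contains the setting. Section 3 proves a representation by a game, which gives the comparison principle. Section 4 proves existence. Section 5 gives applications to games and finance and discusses the assumptions.

\section{Preliminaries}
\subsection{The class of probability measures}
Let $\Omega:=\{\omega\in C([0,1],\R^d):\omega_0=0\}$, with canonical process $B$, raw filtration $\mathcal F$, and $\|\omega\|_t:=\sup_{s\le t}|\omega_s|$. As in \cite{STZ}, $\hat a$ is the pathwise density of $\langle B\rangle$. We fix $0<2\lambda\le\Lambda$ and let $D$ be the set of symmetric matrices $a$ with $2\lambda I\le a\le\Lambda I$.

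We denote by $\mathcal P$ the set of laws of $\int_0^\cdot a_s^{1/2}dW_s$, where $W$ is a Brownian motion and $a$ is a $D$-valued process, progressively measurable for the filtration of $W$. Under each $\PP\in\mathcal P$, the augmented filtration is generated by the Brownian motion $\int\hat a^{-1/2}dB$ (cf.\ \cite{STZ}). A property holds \emph{quasi-surely} (q.s.) if it holds $\PP$-a.s.\ for all $\PP\in\mathcal P$.

A process on $[0,1)$ is \emph{simple} if it equals an $\mathcal F_{\tau_j}$-measurable variable on each $[\tau_j,\tau_{j+1})$, where $0=\tau_0\le\tau_1\le\dots$ are $\mathcal F$-stopping times that increase to $1$ on every path. The times may accumulate at $1$.

\subsection{The nonlinear generator}
Let $\U$ and $\V$ be compact metric spaces. We consider
\begin{equation}\label{H}
H_t(\omega,y,z,\gamma):=\max_{u\in\U}\min_{v\in\V}J_t(\omega,y,z,\gamma;u,v),
\end{equation}
where
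$$J_t:=\tfrac12\tr\big(a_t(\omega_t,u,v)\gamma\big)+F_t(\omega,y,z,u,v),\qquad F_t:=b_t(\omega_t,u,v)\cdot z+f_t(\omega,y,z,u,v).$$
The following conditions are in force throughout, with bounds uniform in the remaining variables.

\textbf{(A1)} \textit{$a_t(x,u,v)\in D$ and $b_t(x,u,v)\in\R^d$ are bounded, continuous, and Lipschitz in $x$.}

\textbf{(A2)} \textit{$f$ is continuous, and $|f_t(\omega,\cdot)-f_t(\omega',\cdot)|\le\rho(\|\omega-\omega'\|_t)$ for a modulus of continuity $\rho$.}

\textbf{(A3)} \textit{$|f_t(\omega,0,0,u,v)|\le\alpha$.}

\textbf{(A4)} \textit{$f$ is Lipschitz in $y$ with constant $\mu$.}

\textbf{(A5)} \textit{$|f_t(\omega,y,z,u,v)-f_t(\omega,y,z',u,v)|\le\nu(1+|z|+|z'|)|z-z'|$.}

\subsection{The terminal values}
We denote by $\mathcal B$ the space of bounded Borel functions $\xi$ on $\Omega$ such that, for some modulus of continuity, again written $\rho$,
\begin{equation}\label{bridge}
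|\xi(\omega)-\xi(\omega')|\le\rho(\|\omega-\omega'\|_1)\quad\text{whenever }\omega_1=\omega'_1 .
\end{equation}
It contains $UC_b(\Omega)$, all bounded Borel functions of $B_1$, and their products.

\subsection{Formulation of the 2BSDE}
\begin{definition}\label{super}
Let $(Y,Z,\Gamma)$ be $\mathcal F$-adapted and c\`adl\`ag on $[0,1)$ on every path, with $Y$ bounded. For $\PP\in\mathcal P$ and $t<1$, set
$$K^\PP_t:=Y_0-Y_t-\int_0^t\Big(H_s(Y_s,Z_s,\Gamma_s)-\tfrac12\tr(\hat a_s\Gamma_s)\Big)ds+\int_0^tZ_sdB_s .$$
The triple is a supersolution of (\ref{key}) if every $K^\PP$ is non-decreasing and $\limsup_{t\uparrow1}Y_t\ge\xi$ q.s. It is a subsolution if every $K^\PP$ is non-increasing and $\liminf_{t\uparrow1}Y_t\le\xi$ q.s.
\end{definition}
The c\`adl\`ag requirement keeps $\Gamma$ from reacting instantly to $\hat a$. Such a reaction is what produces the convex envelope in \cite{STZ}.

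Let $\overline Y_0$ be the infimum of the initial values of supersolutions, and $\underline Y_0$ the supremum of those of subsolutions. For $t<1$, define $\overline Y_t(\omega)$ and $\underline Y_t(\omega)$ in the same way on $[t,1]$, with the past fixed to $\omega$. The shifted data satisfy the same assumptions, so we give the proofs for $t=0$.
\begin{definition}
A process $\mathcal Y$ is a solution of the 2BSDE (\ref{key}) if $\mathcal Y_t(\omega)=\overline Y_t(\omega)=\underline Y_t(\omega)$ for all $t<1$ and $\omega\in\Omega$.
\end{definition}
This equality takes the place of the minimum condition of the convex theory. We do not assert that the infimum or the supremum is attained.

The supersolutions that we construct are of a pathwise kind. We call $(Y,Z,\Gamma)$ an \emph{elementary supersolution} if $Y$ is bounded and there is a simple process $\varphi$, with values in a countable subset of $C^\infty(\R^{1+d})$, such that on every path:
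\begin{itemize}
\item $(Y_t,Z_t,\Gamma_t)=(\varphi,D\varphi,D^2\varphi)(t,B_t)$ and $\partial_t\varphi(t,B_t)+H_t(Y_t,Z_t,\Gamma_t)\le0$;
\item the jumps of $Y$ are non-positive, and $\limsup_{t\uparrow1}Y_t\ge\xi$.
\end{itemize}
By It\^o's formula, it is a supersolution. Elementary subsolutions are defined symmetrically.

\section{Representation and comparison of solutions}
In this section $\xi$ is any bounded Borel function.

\subsection{The associated game}
A \emph{model} is a triple $(\PP,u,v)$, where $\PP\in\mathcal P$, the controls $u,v$ are progressively measurable for the $\PP$-augmented filtration, and $\hat a_t=a_t(B_t,u_t,v_t)$, $dt\times\PP$-a.e.

Every pair of simple controls belongs to a model. Indeed, solve the Lipschitz equation $dX=a_t^{1/2}(X_t,u_t(X),v_t(X))dW$ from one switching time to the next. Since $a$ is bounded, the solution extends continuously to the limit of the switching times, so this limit is $1$.

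In each model, the quadratic BSDE
$$y_t=\xi+\int_t^1F_s(y_s,z_s,u_s,v_s)ds-\int_t^1z_sdB_s$$
has a solution with $y$ bounded and $\int z\,dB$ in $BMO$, and it is unique (cf.\ \cite{KO,HIM}). We write $y_0^{\PP,u,v}$ for its initial value and set
$$\underline V:=\sup_{u\text{ simple}}\ \inf_{(\PP,v)}y_0^{\PP,u,v},\qquad \overline V:=\inf_{v\text{ simple}}\ \sup_{(\PP,u)}y_0^{\PP,u,v},$$
where the inner extrema run over all models with the given control. The \emph{Isaacs condition} states that the maximum and the minimum in (\ref{H}) commute.

\begin{lemma}\label{bsde}
Fix a model and $\eps>0$. Let $Y$ be bounded, with $\liminf_{t\uparrow1}Y_t\le\xi$ and
$$dY_t=Z_tdB_t-\big(F_t(Y_t,Z_t,u_t,v_t)+\eps\big)dt+dN_t\quad\text{on }[0,1),$$
where $N$ is non-decreasing. Then $Y_0\le y_0^{\PP,u,v}+e^\mu\eps$. The symmetric statement also holds.
\end{lemma}
\textbf{Proof:} Choose $c>0$ with $|F(Y,Z,u,v)|+\eps\le c(1+|\hat a^{1/2}Z|^2)$. By It\^o's formula, the finite variation part of $e^{4cY}$ dominates $4c^2e^{4cY}(|\hat a^{1/2}Z|^2-1)dt$. Since $Y$ is bounded, $Y_{1-}$ exists and $\int Z\,dB$ is in $BMO$. In particular $Y_{1-}\le\xi$. By (A4) and (A5),
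$$d(Y-y)=(Z-z)(dB-\beta\,dt)-\big(\ell(Y-y)+\eps\big)dt+dN,$$
with $|\ell|\le\mu$ and $|\beta|\le C(1+|Z|+|z|)$. By Kazamaki's criterion \cite{KAZ}, $B-\int\beta\,dt$ is a martingale under an equivalent measure. Under this measure, with $\Pi_t:=\exp(\int_0^t\ell_sds)$, the process $\Pi(Y-y)+\eps\int\Pi\,dt$ is a bounded submartingale. The claim follows.\hfill$\square$

\begin{lemma}\label{select}
Let $\Delta$ be an adapted $C(\U)$-valued process, c\`adl\`ag on $[0,1)$ on every path, with $\min_\U\Delta_t\le0$. For each $\eps>0$ there is a simple process $u$ with $\Delta_t(u_t)\le\eps$ for all $t<1$.
\end{lemma}
\textbf{Proof:} At $\tau_j$, choose the first point $u$ of a fixed dense sequence with $\Delta_{\tau_j}(u)<\eps/2$. Let $\tau_{j+1}$ be the first later time at which $\Delta_t$ or $\Delta_{t-}$ is at distance at least $\eps/2$ from $\Delta_{\tau_j}$, or $1$ if there is none. Since $\Delta$ is c\`adl\`ag, these stopping times increase to $1$.\hfill$\square$

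\subsection{Representation theorem}
\begin{theorem}\label{rep}
We have $\underline Y_0\le\underline V\le\overline Y_0$. Under the Isaacs condition, also $\underline Y_0\le\overline V\le\overline Y_0$.
\end{theorem}
\textbf{Proof:} Let $(Y,Z,\Gamma)$ be a subsolution, and evaluate $H$ and $J$ along it. Lemma \ref{select} with $\Delta_t(u):=H_t-\min_vJ_t(u,v)$ gives a simple $u$ such that $J_t(u_t,v)\ge H_t-\eps$ for all $v\in\V$. In every model $(\PP,u,v)$ we then have
$$H_t-\tfrac12\tr(\hat a_t\Gamma_t)\le F_t(Y_t,Z_t,u_t,v_t)+\eps .$$
Lemma \ref{bsde} applies and gives $Y_0\le\underline V+e^\mu\eps$.

Now let $(Y,Z,\Gamma)$ be a supersolution and $u$ any simple control. Lemma \ref{select} on $\V$, with $\Delta_t(v):=J_t(u_t,v)-H_t$, gives a simple $v$ such that $J_t(u_t,v_t)\le H_t+\eps$. In the model of $(u,v)$, Lemma \ref{bsde} gives $Y_0\ge y_0^{\PP,u,v}-e^\mu\eps$. Hence $Y_0\ge\underline V$.

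Under the Isaacs condition, the same proof works with the players exchanged.\hfill$\square$

\section{Existence of solutions}
We fix $\xi\in\mathcal B$. Multiply $(Y,Z,\Gamma)$ by $e^{\mu t}$ and $\xi$ by $e^\mu$, and replace $f$ by $e^{\mu t}f_t(\omega,e^{-\mu t}y,e^{-\mu t}z,u,v)-\mu y$. In this way we may assume that $f$ is non-increasing in $y$. Set
$$m(t):=\sup_\Omega|\xi|+\alpha(1-t),\qquad M:=m(-1)+1 .$$
Then $(m,0,0)$ is an elementary supersolution and $(-m,0,0)$ is an elementary subsolution. The constructions below do not use the order of the maximum and the minimum in (\ref{H}). Each statement on supersolutions therefore has a mirror image for subsolutions, obtained by changing signs.

\subsection{The frozen equation}
Let $\mathsf p:\R^d\to\R^d$ be Lipschitz, $\mathbb Z^d$-periodic, and equal to the identity on $\{|x|\le1/4\}$. Given $\bar\omega\in\Omega$ and $\bar x\in\R^d$, define $\sH(t,x,y,z,\gamma)$ by formula (\ref{H}), with $f$ evaluated at the path $\bar\omega$ and $a,b$ evaluated at the point $\bar x+\mathsf p(x-\bar x)$. For $t<0$ we use the coefficients at time $0$. Consider
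\begin{equation}\label{pde}
\partial_tw+\sH(t,x,w,Dw,D^2w)=0 .
\end{equation}
The operator $\sH$ is continuous and non-increasing in $y$. It satisfies the structure condition (3.14) of \cite{CIL} by Example 3.6 there, since the frozen $f$ does not depend on $x$. By the proof of \cite[Theorem 8.2]{CIL}, a viscosity subsolution lies below a viscosity supersolution in a bounded cylinder if it does so on the terminal and lateral boundary. The same comparison principle holds for periodic functions.

\begin{lemma}\label{lip}
Let $s'\in(0,1)$, and let $\phi$ be periodic and $L$-Lipschitz with $|\phi|\le m(s')$. Then (\ref{pde}) has a unique continuous periodic viscosity solution $w$ on $(-1,s']\times\R^d$ with $w(s',\cdot)=\phi$. It satisfies $|w|\le m$, and $w(t,\cdot)$ is Lipschitz with constant $C_0\min\{L,(s'-t)^{-1/2}\}$, where $C_0$ depends only on the data. If $\phi\le\phi'+c$ with $c\ge0$, the solutions satisfy $w\le w'+c$.
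\end{lemma}
\textbf{Proof:} Everything except the Lipschitz bound follows from comparison and Perron's method \cite[Section 4]{CIL}. Let $\mathcal N$ be a standard normal variable, and let $\chi_0(t,r)$ be either
$$Lr\qquad\text{or}\qquad 2M\,\mathrm{Prob}\big(|\mathcal N|\le r/\sqrt{4\lambda(s'-t)}\big).$$
Both functions are concave and increasing in $r\geq0$, and solve $\partial_t\chi_0+2\lambda\partial_r^2\chi_0=0$. For $\kappa>0$, the function $\chi(t,r):=\chi_0(t,e^{\kappa(s'-t)}r)$ thus satisfies
\begin{equation}\label{chi}
\partial_t\chi+2\lambda\chi''+\kappa r\chi'\le0 .
\end{equation}
It suffices to show that, for a suitable $\kappa$ and every $\delta>0$,
$$w(t,x)-w(t,x')-\chi(t,|x-x'|)-\frac{\delta}{1+t}\le0 .$$
Suppose not. By periodicity and the continuity of $w$ at time $s'$, the left-hand side has a positive maximum at a point with $-1<t<s'$ and $r:=|x-x'|>0$.

Let $S$ be the Hessian of $\chi(t,|\cdot|)$ at $x-x'$. Its eigenvalues are $\chi''\le0$ in the direction $e:=(x-x')/r$, and $\chi'/r$ on $e^\perp$. For each $\eps>0$, \cite[Theorem 8.3]{CIL} gives a limiting superjet $(\theta,\chi'e,X)$ of $w$ at $(t,x)$ and a limiting subjet $(\theta',\chi'e,X')$ at $(t,x')$ such that $\theta-\theta'=\partial_t\chi-\delta(1+t)^{-2}$ and
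$$X\zeta\cdot\zeta-X'\zeta'\cdot\zeta'\le(S+2\eps S^2)(\zeta-\zeta')\cdot(\zeta-\zeta'),\quad\zeta,\zeta'\in\R^d .$$
Taking $\zeta=\zeta'\in e^\perp$ and $\zeta=-\zeta'=e$ gives $\tr(X-X')\le4\chi''+O(\eps)$. Write the frozen coefficient as $a=\lambda I+\sigma\sigma^\top$, with $\sigma$ Lipschitz in $x$. Taking for $\zeta,\zeta'$ the columns of $\sigma(x),\sigma(x')$ gives, uniformly in $(u,v)$,
$$\tfrac12\tr\big(a(x)X-a(x')X'\big)\le2\lambda\chi''+Cr\chi'+O(\eps).$$
The two drift terms differ by at most $Cr\chi'$. The difference of the $f$-terms is non-positive, because the gradients agree and $w(t,x)>w(t,x')$. Subtracting the viscosity inequalities and letting $\eps\to0$, we find
$$0\le\partial_t\chi+2\lambda\chi''+2Cr\chi'-\delta(1+t)^{-2}.$$
For $\kappa=2C$ this contradicts (\ref{chi}).\hfill$\square$

\subsection{Construction on one time step}
Let $h=1/N$ be small. Set $s_k:=kh$ for $k\le N-1$, and $s_{N-1+j}:=1-h2^{-j}$ for $j\ge0$. Put
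$$h_k:=s_{k+1}-s_k,\qquad L_k:=C_0h_k^{-1/2},\qquad r_k:=h_k^{1/3},\qquad \eps_k:=h_k^2 .$$
Then $h_k/2\le h_{k+1}\le h_k\le h$, $\sum r_k<\infty$ and $\sum\eps_k\le h$. We take $h$ so small that, for all $k$,
\begin{equation}\label{small}
2M/L_k<r_k\le1/4\quad\text{and}\quad\eps_k\exp(h_k^{-1/6})\ge2M .
\end{equation}
Let $\mathcal L_k$ be the set of periodic $L_k$-Lipschitz functions $\phi$ with $|\phi|\le m(s_k)$. For $\phi\in\mathcal L_{k+1}$, let $T\phi:=w(s_k,\cdot)$, where $w$ solves (\ref{pde}) with $w(s_{k+1},\cdot)=\phi$. By Lemma \ref{lip}, $T\phi\in\mathcal L_k$.

\begin{lemma}\label{step}
Fix $k$, $\bar\omega$, $\bar x$ and $\phi\in\mathcal L_{k+1}$, and set $\tau:=s_{k+1}\wedge\inf\{t\ge s_k:|B_t-\bar x|\ge r_k\}$. On the event $\{L_k|B_{s_k}-\bar x|\le2M\}$ there is an adapted process $\tilde Y$ on $[s_k,\tau)$, with $|\tilde Y|\le M$, that has the following properties.
\begin{enumerate}
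\item[(i)] On every path, $\tilde Y$ consists of finitely many pieces $\varphi(t,B_t)$, separated by stopping times at which it jumps down. The functions $\varphi$ come from a finite family of smooth functions, and $\partial_t\varphi+\sH(\cdot,\varphi,D\varphi,D^2\varphi)\le0$ at $(t,B_t)$.
\item[(ii)] $\tilde Y_{s_k}\le T\phi(\bar x)+L_k|B_{s_k}-\bar x|+\kappa_1\eps_k$, where $\kappa_1$ depends only on the data.
\item[(iii)] $\tilde Y_{\tau-}\ge m(\tau)$ if $|B_\tau-\bar x|=r_k$, and $\tilde Y_{\tau-}\ge\phi(B_\tau)$ otherwise.
\end{enumerate}
\end{lemma}
\textbf{Proof:} Let $Q:=[s_k-h_k,s_{k+1}]\times\{|x-\bar x|\le r_k\}$, and let $\partial^*Q$ be its terminal and lateral boundary.

\textbf{Step 1: a barrier.} Define
$$\psi(t,x):=\eps_k\exp\Big(\sqrt{1+|x-\bar x|^2/h_k}+\kappa_0(s_{k+1}-t)/h_k\Big),\qquad\bar w:=\min\{w+\psi,m\}.$$
We have $|D\psi|\le\psi h_k^{-1/2}$ and $D^2\psi\le2\psi h_k^{-1}I$. Where $w+\psi<m$ we have $\psi\le2M$. The gradient of any test function for $w$ is bounded by $C_0L_{k+1}\le2C_0^2h_k^{-1/2}$. By (A1), (A5) and monotonicity in $y$, adding $\psi$ therefore increases $\sH$ there by at most $C\psi/h_k$, where $C$ depends only on the data.

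Choose $\kappa_0:=C$. Then $\bar w$ is a viscosity supersolution of (\ref{pde}) in $Q$, with $|\bar w|\le m$ and $\bar w(s_{k+1},\cdot)\ge\phi$. By (\ref{small}), $\bar w=m$ on the lateral boundary. Moreover,
\begin{equation}\label{start}
\bar w(s_k,x)\le T\phi(\bar x)+L_k|x-\bar x|+e^{1+2M/C_0+\kappa_0}\eps_k\quad\text{if }L_k|x-\bar x|\le2M .
\end{equation}

\textbf{Step 2: a piecewise smooth approximation.} A \emph{patch} is a pair $(E,\varphi)$, where $E\subset Q$ is compact, $\varphi\in C^\infty(\R^{1+d})$ is a classical supersolution on $E$, and $\varphi\ge\bar w$ on $E\cap\partial^*Q$. For a finite family of patches that contains $(Q,m)$, let $\tilde w(t,x)$ be the minimum of $\varphi(t,x)$ over the patches with $(t,x)\in E$. The family is an \emph{atlas} if, for each of its patches, $\varphi>\tilde w$ on the boundary of $E$ relative to $Q$.

The union of two atlases is an atlas. For an atlas, the minimum is always attained by a patch that contains the point in its relative interior. Hence $\tilde w$ is a continuous viscosity supersolution. Also $\tilde w\ge\bar w$ on $\partial^*Q$, so $|\tilde w|\le m$ by comparison.

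Let $w^*$ be the infimum of $\tilde w$ over all atlases. It is upper semicontinuous, and $w^*\le m=\bar w$ on the lateral boundary. For $|x_0-\bar x|\le r_k$ and $\delta>0$, the function
$$\bar w(s_{k+1},x_0)+\delta+A|x-x_0|^2+A'(s_{k+1}-t)$$
defines a patch with $E=Q$ if first $A$ and then $A'$ are large. Thus $w^*\le\bar w$ on all of $\partial^*Q$.

We claim that $w^*$ is a viscosity subsolution. Otherwise there is a smooth $\varphi$ that touches $w^*$ strictly from above at an interior point and is a strict supersolution there. For a small closed ball $E$ around this point and a small $\delta>0$, the pair $(E,\varphi-\delta)$ is a patch and $w^*<\varphi-\delta$ on $\partial E$. By compactness, some atlas has $\tilde w<\varphi-\delta$ on $\partial E$. Adding the new patch gives an atlas whose minimum lies below $w^*$ at the point of contact, which is absurd.

By comparison, $w^*\le\bar w$ for $t>s_k-h_k$. By compactness again, we can fix an atlas with $\tilde w(s_k,\cdot)\le\bar w(s_k,\cdot)+\eps_k$.

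\textbf{Step 3: the process.} Choose $\delta\in(0,1)$ such that $\varphi-\tilde w>\delta$ on the relative boundary of every patch of this atlas. At time $s_k$, select the first patch that realizes $\tilde w$ at the current point. Follow $\varphi(t,B_t)$ until $\varphi-\tilde w$ reaches $\delta$, which happens before the path leaves the patch. Then select again, and continue up to $\tau$.

Each $\varphi-\tilde w$ is uniformly continuous on $Q$, so a continuous path causes only finitely many switches. This gives (i), with $\tilde w(t,B_t)\le\tilde Y_t\le\tilde w(t,B_t)+\delta$. Property (ii) follows from (\ref{start}), and (iii) from $\tilde w\ge\bar w$ on $\partial^*Q$.\hfill$\square$

\subsection{From trees to supersolutions}
A \emph{chain} is a finite or infinite sequence $\mathbf x=(x_0,x_1,\dots)$ with $x_0=0$ and $|x_{j+1}-x_j|\le r_j$. Let $\omega^{\mathbf x}\in\Omega$ interpolate the points $(s_j,x_j)$ linearly. For a finite chain, $\omega^{\mathbf x}$ is constant after the last point. For an infinite chain, $\omega^{\mathbf x}_1=\lim x_j$. If $\mathbf x=(x_0,\dots,x_k)$, we write $T_{\mathbf x}$ for the operator $T$ on $[s_k,s_{k+1}]$ with $\bar\omega=\omega^{\mathbf x}$ and $\bar x=x_k$.

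An \emph{upper tree} is a countable rooted tree with the following labels. Each node $n$ of depth $k$ carries a chain $\mathbf x=(x_0,\dots,x_k)$ extending that of its parent, a number $c(n)$ with $|c(n)|\le m(s_k)$, and a function $\phi_n\in\mathcal L_{k+1}$. We require:
\begin{enumerate}
\item[(T1)] $T_{\mathbf x}\phi_n(x_k)\le c(n)+\eps_k$;
\item[(T2)] if $|x-x_k|\le r_k$ and $\phi_n(x)<m(s_{k+1})$, then some child $n'$, with last point $x'$, satisfies $c(n')+L_{k+1}|x-x'|<\phi_n(x)+\eps_k$;
\item[(T3)] along every infinite branch $(n_k)$, with chain $\mathbf x$, we have $\limsup_kc(n_k)\ge\xi(\omega^{\mathbf x})$.
\end{enumerate}
A \emph{lower tree} is the mirror image of an upper tree. Set $\eta:=\rho(2h^{1/3})$ and $e_k:=(\kappa_1+2)\sum_{j\ge k}\eps_j$. Both $\eta$ and $e_0$ tend to $0$ with $h$.

\begin{lemma}\label{tree}
An upper tree whose root carries the number $c$ yields an elementary supersolution with $Y_0\le c+2\eta+e_0$. A lower tree yields an elementary subsolution with $Y_0\ge c-2\eta-e_0$.
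\end{lemma}
\textbf{Proof:} We construct $Y$ step by step. At any time $t$ with $Y_{t-}\ge m(t)$ we may \emph{stop}, which means that $(Y,Z,\Gamma):=(m,0,0)$ from then on. If we have not stopped by time $s_k$, we hold an $\mathcal F_{s_k}$-measurable node $n$ of depth $k$, with chain $\mathbf x$, such that
\begin{gather}
|B_t-x_j|\le r_j\ \text{ for }t\in[s_j,s_{j+1}],\ j<k,\qquad L_k|B_{s_k}-x_k|\le2M,\label{I1}\\
Y_{s_k-}\ge c(n)+L_k|B_{s_k}-x_k|+\eta(2-s_k)+e_k .\label{I2}
\end{gather}
For $k=0$ we take the root, with the convention $Y_{0-}:=c+2\eta+e_0$.

Apply Lemma \ref{step} to $(\omega^{\mathbf x},x_k,\phi_n)$, and set
$$Y_t:=\tilde Y_t+\eta(2-t)+e_{k+1}+\eps_k,\quad s_k\le t<\tau .$$
By (ii), (T1) and (\ref{I2}), we have $Y_{s_k}\le Y_{s_k-}$. Up to $\tau$ we have $\|B-\omega^{\mathbf x}\|_t\le2h^{1/3}$ and $|B_t-x_k|\le1/4$. Hence $H_t(Y_t,Z_t,\Gamma_t)\le\sH(t,B_t,\tilde Y_t,Z_t,\Gamma_t)+\eta$. The term $\eta(2-t)$ absorbs this error, so $Y$ satisfies the differential inequality of an elementary supersolution.

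If $|B_\tau-x_k|=r_k$, or if $\tau=s_{k+1}$ and $\phi_n(B_\tau)=m(\tau)$, then $Y_{\tau-}\ge m(\tau)$ by (iii), and we stop. Otherwise $\tau=s_{k+1}$, and we move to the first child given by (T2) for $x=B_{s_{k+1}}$. By (T2) and (iii), both (\ref{I1}) and (\ref{I2}) hold for $k+1$.

The process $Y$ is bounded. If we stop, then $Y_{1-}=\sup|\xi|\ge\xi$. If we never stop on the path $\omega$, we follow an infinite branch with chain $\mathbf x$. By (\ref{I1}), $\|\omega-\omega^{\mathbf x}\|_1\le2h^{1/3}$, and, since $r_j\to0$, the endpoints agree exactly: $\omega_1=\omega_1^{\mathbf x}$. By (\ref{I2}), (T3) and (\ref{bridge}),
$$\limsup_{t\uparrow1}Y_t(\omega)\ge\limsup_kc(n_k)+\eta\ge\xi(\omega^{\mathbf x})+\eta\ge\xi(\omega).$$
The second assertion is the mirror image of the first.\hfill$\square$

\subsection{Existence result}
We use Martin's theorem (\cite{M1}; see \cite[Theorem 20.5]{Ke}) in the following form. Two players alternate forever in choosing moves from arbitrary non-empty sets, which may depend on the earlier moves. If the set of plays won by the first player is Borel for the product of the discrete topologies, then one of the players has a winning strategy.

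\begin{proposition}\label{alt}
Let $|c|\le m(0)$ and $\eps>0$. There exists an elementary subsolution with $Y_0\ge c-\eps$, or there exists an elementary supersolution with $Y_0\le c+\eps$.
\end{proposition}
\textbf{Proof:} Choose $h$ with $2\eta+e_0\le\eps$. By Lemma \ref{tree}, it suffices to find a lower tree or an upper tree whose root carries $c$.

\textbf{Step 1: an auxiliary game.} Start from $x_0:=0$ and $c_0:=c$. In round $k$, given $\mathbf x=(x_0,\dots,x_k)$ and $c_k$, Player I chooses $\phi\in\mathcal L_{k+1}$. We call this move \emph{legal} if
$$T_{\mathbf x}\phi(x_k)\ge c_k .$$
Player II then chooses $x_{k+1}$ with $|x_{k+1}-x_k|\le r_k$, and we set $c_{k+1}:=\phi(x_{k+1})$. Player I wins if all his moves are legal and $\liminf_kc_k\le\xi(\omega^{\mathbf x})$, where $\mathbf x$ is the infinite chain.

Each $c_k$, and the legality of each move, depends on finitely many moves. Since $\sum r_k<\infty$, the path $\omega^{\mathbf x}$ is a continuous function of the play. So the winning set is Borel, and one of the players has a winning strategy.

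\textbf{Step 2: Player I wins.} The nodes are the positions consistent with his strategy in which Player II has always chosen from a fixed countable dense subset of the current ball. At a node $n$, put $c(n):=c_k$ and let $\phi_n$ be his next move. This move is legal, which gives the mirror image of (T1). For a child $n'$ with last point $x'$ close to $x$,
$$c(n')-L_{k+1}|x-x'|\ge\phi_n(x)-2L_{k+1}|x-x'|>\phi_n(x)-\eps_k .$$
This is the mirror image of (T2). That of (T3) is the winning condition. We have a lower tree.

\textbf{Step 3: Player II wins.} Let $n$ be a position consistent with her strategy in which all moves have been legal, and put $c(n):=c_k$. Write $x^\phi$ for her reply to a legal move $\phi$. We have
\begin{equation}\label{pos}
\phi(x^\phi)>-m(s_{k+1}).
\end{equation}
Otherwise Player I would win by playing the constants $-m(s_j)$ from then on. These moves are legal by Lemma \ref{lip}. Define, with $\inf\emptyset=+\infty$,
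$$\phi_n(x):=m(s_{k+1})\wedge\inf_{\phi\text{ legal}}\big\{\phi(x^\phi)+L_{k+1}\dist(x,x^\phi+\mathbb Z^d)\big\},\qquad\phi':=(\phi_n-\eps_k)\vee(-m(s_{k+1})).$$
Both functions belong to $\mathcal L_{k+1}$. If $\phi'$ were legal, the definition of $\phi_n$ and (\ref{pos}) would give
$$\phi_n(x^{\phi'})\le\phi'(x^{\phi'})=\phi_n(x^{\phi'})-\eps_k,$$
which is impossible. Hence $T_{\mathbf x}\phi'(x_k)<c_k$. Since $\phi_n\le\phi'+\eps_k$, Lemma \ref{lip} yields (T1).

Let $|x-x_k|\le r_k$ and $\phi_n(x)<m(s_{k+1})$. For each legal $\phi$ we have $|x-x^\phi|\le1/2$, so $\dist(x,x^\phi+\mathbb Z^d)=|x-x^\phi|$. Thus some legal $\phi$ satisfies
$$\phi(x^\phi)+L_{k+1}|x-x^\phi|<\phi_n(x)+\eps_k .$$
This inequality is an open condition on $x$, so countably many moves $\phi$ serve all such $x$. We take the resulting positions as the children of $n$, and (T2) holds.

Start from the initial position and iterate. Every infinite branch is a play with legal moves that Player II wins. Along it $\liminf_kc_k>\xi(\omega^{\mathbf x})$, which gives (T3). We have an upper tree.\hfill$\square$

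We arrive at the main result of the paper.

\begin{theorem}\label{main}
Let (A1)--(A5) hold and let $\xi\in\mathcal B$. Then the 2BSDE (\ref{key}) has a unique solution $\mathcal Y$, and $\mathcal Y_0=\underline V$. For each $\eps>0$ there are an elementary subsolution and an elementary supersolution whose initial values are within $\eps$ of $\mathcal Y_0$.
\end{theorem}
\textbf{Proof:} By Theorem \ref{rep}, $-m(0)\le\underline Y_0\le\underline V\le\overline Y_0\le m(0)$. Put $c:=\underline V+2\eps$. If $c>m(0)$, take the supersolution $(m,0,0)$. Otherwise apply Proposition \ref{alt}. Its first alternative would contradict $\underline Y_0\le\underline V$. In both cases we obtain an elementary supersolution with $Y_0\le\underline V+3\eps$. In the same way, $c:=\underline V-2\eps$ gives an elementary subsolution with $Y_0\ge\underline V-3\eps$. Hence $\underline Y_0=\underline V=\overline Y_0$. The same argument applies at every $(t,\omega)$ with $t<1$.\hfill$\square$

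\begin{remark}
Lemma \ref{tree} uses the past only through (\ref{I1}) and (\ref{I2}). A tree built for $(t,\omega)$ therefore serves every $\omega'$ with $\|\omega-\omega'\|_t\le h$, at an additional cost $O(\sqrt h)$. Consequently $\mathcal Y_t$ is uniformly continuous in $\omega$ for each $t<1$, and $\mathcal Y$ is adapted.
\end{remark}

\section{Application to games and finance}
\subsection{Zero-sum games with controlled volatility}
Theorems \ref{rep} and \ref{main} give the following result.
\begin{theorem}\label{game}
Let (A1)--(A5) and the Isaacs condition hold. Then $\underline V=\overline V=\mathcal Y_0$ for every $\xi\in\mathcal B$. In particular, each player has a simple feedback control that is $\eps$-optimal against all controls of the opponent.
\end{theorem}
If $f$ does not depend on $(y,z)$, Girsanov's theorem shows that $y_0^{\PP,u,v}$ is the expectation of $\xi+\int_0^1f_tdt$ for the state equation
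$$dX_t=b_t(X_t,u_t,v_t)dt+a_t^{1/2}(X_t,u_t,v_t)dW_t .$$
So the classical game with bounded, Lipschitz and non-degenerate coefficients has a value, under the Isaacs condition, for every bounded Borel terminal payoff $g(X_1)$.

If $\V$ is a single point, $\U=D$ and $a_t(x,u)=u$, the theorem reads $\mathcal Y_0=\sup_{\PP\in\mathcal P}y_0^\PP$. This is the representation formula of \cite{STZ,PZ,Lin}, so our solution agrees with theirs in the convex case.

\subsection{Robust utility maximization with a general utility}
In \cite{MPZ,Lin}, the special form of the utility function removes the wealth variable and leaves a convex 2BSDE. For a general utility this reduction is lost, and both the investor and the market act on the volatility of the state. Let the returns $R$ of $d-1$ stocks and the gains $X$ satisfy
$$dR_t=\beta_tdt+\Sigma_t^{1/2}dW_t,\qquad dX_t=\pi_t\cdot dR_t+\varsigma\,dW^0_t .$$
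The portfolio $\pi$ takes values in a compact set $\U$, which need not be convex. The unknown pair $(\beta,\Sigma)$ takes values in a compact set $\V$, with $\Sigma$ positive definite. The last term, with $\varsigma>0$ and $W^0$ independent of $W$, is an uninsurable background risk. We need it for uniform ellipticity.

Let the liability $\ell(R)$ be bounded and Borel and satisfy (\ref{bridge}). Let $U$ be bounded and uniformly continuous, not necessarily concave. Take $B=(R,X)$, $f=0$ and
$$a=\begin{pmatrix}\Sigma&\Sigma\pi\\ \pi^\top\Sigma&\pi^\top\Sigma\pi+\varsigma^2\end{pmatrix},\qquad b=\begin{pmatrix}\beta\\ \pi\cdot\beta\end{pmatrix},\qquad\xi=U(x+X_1-\ell(R)).$$
Then (A1)--(A5) hold and $\xi\in\mathcal B$. Theorem \ref{main}, which does not need the Isaacs condition, gives
$$\sup_{\pi\text{ simple}}\ \inf_{(\beta,\Sigma)}\E\big[U(x+X_1-\ell(R))\big]=\mathcal Y_0 .$$
Elementary subsolutions provide $\eps$-optimal portfolios through Lemma \ref{select}, and elementary supersolutions provide the matching upper bounds.

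\subsection{Some remarks on the class of terminal values}
In this subsection $d=2$, $\U=\V=[1,3]$, $a=\mathrm{diag}(u,v)$, $b=0$ and $f=0$. The Isaacs condition holds.

\begin{remark}\label{false}
Condition (\ref{bridge}) cannot simply be dropped. In the spirit of Buckdahn's example (see \cite{PhZ}), let $\xi$ be the indicator of the Borel set $\{\langle B^1\rangle\equiv\langle B^2\rangle\}$. Against a simple $v$, the maximizer plays $u=v$. Against a simple $u$, the minimizer plays $v=3$ when $u<2$, and $v=1$ otherwise. Thus $\underline V=0$ and $\overline V=1$. By Theorem \ref{rep}, the 2BSDE has no solution.
\end{remark}

We finally show that the use of determinacy is unavoidable. For $\mathcal A\subset\{+,-\}^{\mathbb N}$, consider the game in which two players alternately choose signs, and the first player wins if the resulting sequence is in $\mathcal A$.

\begin{proposition}\label{converse}
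To each $\mathcal A$ one can associate a set $E_{\mathcal A}\subset\R^2$, which is Borel (analytic) if $\mathcal A$ is Borel (analytic), with the following property. If the conclusion of Proposition \ref{alt} holds for $\xi=\mathbf 1_{E_{\mathcal A}}(B_1)$, $c=1/2$ and $\eps=1/4$, then the game $\mathcal A$ is determined.
\end{proposition}
\textbf{Proof:} \textbf{Step 1: signals.} Let $T,p>0$. We construct closed sets $C^\pm\subset\R$ at positive distance, and feedbacks $\sigma^\pm$ with $(\sigma^\pm)^2\in[1,3]$, such that the solution of $dX=\sigma^\pm(t,X)dW$ satisfies $X_T\in C^\pm$ with probability at least $1-p$, from any starting point.

Fix a small $\delta>0$, an integer $n$, and $T_0:=0$. Given $T_{j-1}<T$, take $q_j$ large and put $T_j:=T-\delta^2q_j^{-2}$. Set $(\sigma^\pm)^{-2}:=\frac23\pm\frac13\cos(q_jx)$ on $[T_{j-1},T_j)$ for $j\le n$, and $\sigma^\pm:=1$ after $T_n$.

On the $j$-th interval, $q_jX$ modulo $2\pi$ is an ergodic diffusion on the circle, run for the time $q_j^2(T_j-T_{j-1})$. Its invariant density is proportional to $\frac23\pm\frac13\cos$. For $q_j$ large, the conditional mean of $\cos(q_jX_{T_j})$ at time $T_{j-1}$ is therefore within $\delta$ of $\pm\frac14$. Also $\E|\cos(q_jX_T)-\cos(q_jX_{T_j})|\le2\delta$. By the orthogonality of martingale differences, $S(x):=\frac1n\sum_{j\le n}\cos(q_jx)$ satisfies
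$$\E\big|S(X_T)\mp\tfrac14\big|\le3\delta+n^{-1/2}.$$
For small $\delta$ and large $n$, the sets $C^\pm:=\{\pm S\ge\frac18\}$ have the required property.

\textbf{Step 2: the payoff.} Let $p_k:=2^{-k}/100$ and $t_0:=0$. Given $t_k$, apply Step 1 with $T=1-t_k$ and $p=p_k$ to obtain $C_k^\pm$. Choose $\delta_k>0$ with $\dist(C_k^+,C_k^-)>6\delta_k$, and with $\delta_k\le\delta_{k-1}/2$ if $k\ge1$. Choose $t_{k+1}\in(\frac{1+t_k}2,1)$ such that any continuous martingale with $\hat a\le3I$ moves by more than $\delta_k/2$ on $[t_{k+1},1]$ with probability at most $p_{k+1}$.

The $k$-th signal of a point $x\in\R^2$ is read from $x^1$ if $k$ is even, and from $x^2$ if $k$ is odd. It equals $\pm$ if this coordinate is within $2\delta_k$ of $C_k^\pm$, and it is invalid otherwise. Let $x\in E_{\mathcal A}$ if all its signals are valid and form a sequence in $\mathcal A$, or if its first invalid signal has an odd index.

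\textbf{Step 3: a winning strategy.} Let $Y$ be an elementary supersolution with $Y_0\le3/4$. Starting from any history, we may prescribe the volatility of $B^1$ as in Step 1, and choose that of $B^2$ by Lemma \ref{select} so that it nearly minimizes $v\Gamma^{22}$. By It\^o's formula, $Y$ is then a bounded supermartingale, up to an arbitrarily small drift. In particular $Y\ge0$.

The second player builds a path as the game proceeds. At stage $k$, she extends it over $[t_k,t_{k+1}]$ so that:
\begin{itemize}
\item it moves by at most $\delta_{k-1}/2$, if $k\ge1$;
\item if $k$ is even and her opponent has just played $\pm$, then $B^1_{t_{k+1}}$ is within $\delta_k$ of $C_k^\pm$;
\item $Y$ stays below $0.9$, and $Y_{t_{k+1}}\le(Y_{t_k}+p_k)/(1-3p_k)$.
\end{itemize}
Such an extension exists. The first two conditions hold with probability at least $1-3p_k$ under the above law. The third then holds for some such path, by optional stopping of $Y\ge0$ at the level $0.9$, because $(3/4+\sum p_k)/\prod(1-3p_k)<0.9$. If $k$ is odd, she plays $+$ when $B^2_{t_{k+1}}$ is within $3\delta_k$ of $C_k^+$, and $-$ otherwise.

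The resulting path $\omega$ belongs to $\Omega$, and $|\omega_1-\omega_{t_{k+1}}|\le\delta_k$ for all $k$. So all even signals of $\omega_1$ are valid, and every valid signal equals the sign played at that stage. Since $\xi(\omega)\le\limsup Y\le0.9$, we have $\omega_1\notin E_{\mathcal A}$. Hence all signals are valid, and the sequence played is not in $\mathcal A$. Her strategy is winning.

Symmetrically, an elementary subsolution with $Y_0\ge1/4$ gives a winning strategy to the first player.\hfill$\square$

Thus Proposition \ref{alt} implies Borel determinacy, which cannot be proved in Zermelo set theory (Friedman \cite{Fr}). Its extension to indicators of analytic sets would imply analytic determinacy, which cannot be proved in ZFC (Harrington \cite{Ha}). The convex theory does cover such terminal values \cite{NvH}, so the measurable selection arguments used there cannot carry over.

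\end{document}
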